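\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{headcor}[headthm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Boundedness of Canonical Models in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

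\begin{abstract}
We prove that, in every characteristic $p>0$, the $\varepsilon$-lc projective varieties of fixed dimension with ample canonical divisor of bounded volume form a bounded family. In particular this holds for canonical models of varieties of general type. The proof assumes neither resolution of singularities nor the minimal model program.
\end{abstract}
\maketitle

\section{Introduction}

A moduli space of varieties of general type can be of finite type only if canonical models of given dimension and volume form a bounded family. In characteristic zero this follows from the work of Hacon--McKernan, Takayama and Tsuji \cite{HM,Tak,Tsu}, and Hacon--McKernan--Xu extended it to stable pairs \cite{HMX}.

In positive characteristic, canonical surfaces are bounded by the work of Ekedahl \cite{Eke}. Surfaces with worse singularities were treated by Alexeev and by Hacon--Kov\'acs \cite{Ale,HK}. Zhang obtained effective birationality for minimal terminal threefolds that are Gorenstein or irregular \cite{Zha}. Recent boundedness results concern Fano varieties: threefolds in large characteristic \cite{Jia}, varieties whose global $F$-signature is bounded below \cite{Fsig}, and del Pezzo surfaces over imperfect fields \cite{BM,BD}.

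To our knowledge, boundedness of canonical models has remained open in positive characteristic from dimension three on. The proof in characteristic zero uses resolution of singularities, Kawamata--Viehweg vanishing and invariance of plurigenera. In characteristic $p$ the first is unknown in dimension at least four, and the other two are false. We settle the problem in every dimension.

\begin{headthm}\label{thm:main}
Fix a prime $p$, an integer $n\ge1$ and real numbers $\varepsilon,v_0>0$. There is an integer $m>0$ with the following property. Let $X$ be an $\varepsilon$-lc projective variety of dimension $n$ over an algebraically closed field of characteristic $p$, with $K_X$ ample and $K_X^n\le v_0$. Then $mK_X$ is a very ample Cartier divisor.
\end{headthm}

Canonical models are the case $\varepsilon=1$. The integer $m$ that we obtain is not effective.

\medskip
\noindent\textbf{Strategy of the proof.}
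The generic fibres that occur are defined over imperfect fields and may be geometrically non-reduced. As in \cite{PW,BD}, we study them through their absolute differentials. These give a Cartier operator, and a log discrepancy for every real valuation in the manner of Temkin and Canton \cite{Tem,Can}. A filtration preserved by the Cartier operator is dominated by a valuation of controlled log discrepancy (Lemma~\ref{lem:val}). This takes the place of vanishing theorems.

Resolution is replaced by Theorem~\ref{thm:retract}: in a bounded family, log discrepancies are controlled by divisors of bounded complexity. We apply it to the fibres of a fibration constructed from the directions in which $K_X$ is smallest. It follows that $K_X$ cannot be very small on these fibres, so a bounded pluricanonical system is birational (Theorem~\ref{thm:M}). The construction of the fibration is modelled on \cite{EKL,HwK}, and its use on \cite{Bir}. We also obtain a uniform Izumi inequality.

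The remaining task is to pass from birational boundedness to boundedness. We degenerate fat points along arcs of the cone over $X$, in the spirit of Angehrn--Siu \cite{AS}. This produces a bounded variety $W$ with a birational morphism $W\to X$, and shows that the fibres of this morphism are bounded. An induction using Keel's extension argument \cite{Kee} then gives a uniform base point free multiple of $K_X$.

\begin{headcor}\label{cor:main}
The varieties in Theorem~\ref{thm:main} are geometric fibres of one projective family of finite type over $\mathbb F_p$. In particular, their volumes and the Cartier indices of their canonical divisors take finitely many values.
\end{headcor}

\section{Preliminaries}

\subsection{Notation and conventions}

The prime $p$ is fixed, $Q$ denotes a power of $p$, and $k$ is algebraically closed of characteristic $p$. A \emph{function field} is a finitely generated extension of $k$. Valuations are real and trivial on $k$ unless stated otherwise, and carry the topology of pointwise convergence. We write $v(D)$ for the value of $v$ on a $\mathbb Q$-Cartier divisor $D$.

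A normal variety $X$ is \emph{$\varepsilon$-lc} if $K_X$ is $\mathbb Q$-Cartier and every prime divisor on every normal birational model has log discrepancy at least $\varepsilon$.

If an integral subvariety of $\mathbb P^{u-1}$ over any field has dimension $j$ and degree $\delta$ and lies in no hyperplane, then
\begin{equation}\label{eq:deg}
u\le (j+1)\delta.
\end{equation}
Indeed, passing to the generic hyperplane section lowers $h^0(\cO(1))$ by at most $h^0(\cO)\le\delta$.

\subsection{Absolute differentials and log discrepancies}

Let $K$ be a function field of transcendence degree $n$, and let $\eta$ be a nonzero element of $\omega_K=\bigwedge^n\Omega_{K/\mathbb F_p}$. For $Q=p^e$ put $T_Q(f)=\mathcal C^e(f\eta)/\eta$, where $\mathcal C$ is the Cartier operator. For a $p$-basis $x=(x_1,\dots,x_n)$ put $J_x=\dlog x_1\wedge\dots\wedge\dlog x_n/\eta$. Then
\begin{equation}\label{eq:T}
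T_Q(g^Qf)=gT_Q(f),\qquad T_Q(J_x)=J_x,\qquad
f\cdot(dx/\eta)^{Q-1}=\sum_{0\le\alpha_j<Q}T_Q\bigl(fx^{(Q-1)\mathbf 1-\alpha}\bigr)^Qx^\alpha,
\end{equation}
where $\mathbf 1=(1,\dots,1)$. For a valuation $v$ of $K$, set
$$A(\eta;v)=\sup_x\,\bigl(-v(J_x)\bigr).$$
This is lower semicontinuous in $v$, and $A(f\eta;v)=v(f)+A(\eta;v)$. It does not decrease when $v$ is extended to a finite separable extension. For a prime divisor $E$ it equals $1+\ord_E\eta$.

\begin{lemma}\label{lem:cartier}
If $A=A(\eta;v)$ is finite, then $v(T_Qf)+A\ge (v(f)+A)/Q$ for all $f\in K$.
\end{lemma}

\begin{proof}
We may assume $Q=p$. Choose $x$ with $\delta=A+v(J_x)$ small. Replacing $x_j$ by $f$ multiplies $J_x$ by $x_j\partial_jf/f$. Hence $x_j\partial_j$ lowers $v$ by at most $\delta$. Now use
$(T_pf)^p=J_x^p\prod_j\bigl(1-(x_j\partial_j)^{p-1}\bigr)(f/J_x)$
and let $\delta\to0$.
\end{proof}

\subsection{Abhyankar valuations}

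Write $\wt f$ for the leading term of $f$ in $\operatorname{gr}_vK$, and $\wt K$ for the fraction field of this ring. Suppose that $v$ is trivial on a subfield $k_0$. Elements $h_1,\dots,h_j$ are \emph{independent} over $k_0$ if their leading terms are algebraically independent over $k_0$. Equivalently, $v$ is monomial on $k_0[h]$, which is a closed condition on $v$. The valuation is \emph{Abhyankar} if there are $\trdeg K/k_0$ independent elements. The same definitions apply to valuations of any rank. Being Abhyankar passes to subfields and finite extensions.

We use local uniformization of Abhyankar valuations of any rank over any ground field \cite{KK,Cut}. Such a valuation dominates a regular local ring of a model, with parameters $x_1,\dots,x_l$ whose values form a basis of the value group. After blowing up strata of $x_1\cdots x_l=0$, finitely many given functions become units times Laurent monomials.

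Over an $F$-finite field, complete the parameters to a $p$-basis by lifting a $p$-basis of the residue field. Its logarithmic top form changes by a unit under these blowups, so we can make $\eta$ monomial too. We call a small affine neighbourhood of the centre a \emph{chart}, and the divisors $x_t=0$ its \emph{boundary divisors}. On the monomial valuations of a chart, $A(\eta;\cdot)$ is an integral linear function of the weights.

If $v$ is Abhyankar, the leading terms of this $p$-basis $x$ form a $p$-basis of $\wt K$. Define $\wt\eta\in\omega_{\wt K}$ by $\wt\eta=\dlog\wt x/\wt{J_x}$. The monomials $x^\alpha$ with $0\le\alpha_j<Q$ are $v$-orthogonal over $K^Q$. It follows that $\wt\eta$ does not depend on the choice of such a $p$-basis. It also follows that its operator $\wt T_Q$ sends $\wt f$ either to zero or to the leading term of $T_Qf$.

\begin{lemma}\label{lem:perturb}
Let $w$ be an Abhyankar valuation of $K/k$, let $u$ be a multiple of a divisorial valuation of $\wt K$, and let $S\subset K^\times$ be finite. For small $s>0$ there is a valuation $w_s$ with
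$$w_s(f)=w(f)+su(\wt f)\quad(f\in S),\qquad A(\eta;w_s)\le A(\eta;w)+sA(\wt\eta;u).$$
Let $t$ be a tuple in $S$ that is independent over $k$ for $w$, with $u$ trivial on $k(\wt t)$. Then $t$ is independent for $w_s$. So is $(t,z)$, if $z\in S$ and $u(\wt z)\ne0$.
\end{lemma}

\begin{proof}
The lexicographic valuation $\nu(f)=(w(f),u(\wt f))$ is Abhyankar. Choose a chart for $\nu$ on which $S$ and $\eta$ are monomial, and let $w_s$ be monomial with weights $w(x_t)+su(\wt x_t)$. Then $A(\eta;w_s)=-w(J_x)-su(\wt{J_x})$, which gives the inequality. The tuples in question are independent for $\nu$. Their leading terms are the same monomials for $\nu$ and for $w_s$.
\end{proof}

\subsection{Bounded families}

We use ultraproducts. From Lemma~\ref{lem:bounded} on, objects depend on a suppressed index $i\in\mathbb N$. Statements hold for almost all $i$ with respect to a fixed nonprincipal ultrafilter, and $O(\cdot)$ and $o(\cdot)$ refer to $i$. A threshold in a phrase such as ``for large $Q$'' may depend on $i$. A quantity that is $O(1)$ for every sequence of auxiliary choices is bounded uniformly in these choices.

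Let $k_0\subset K$ be function fields of bounded transcendence degree, with ultraproducts $k_0^*\subset K^*$. Suppose that $K/k_0$ is given with a bounded number of generators. They generate a subfield $K^b\subset K^*$ over $k_0^*$. We say that $K/k_0$ is \emph{bounded} if $\trdeg K^b/k_0^*=\trdeg K/k_0$.

In that case, by \cite{vdDS}, a model of $K^b$ over $k_0^*$ gives a model of $K$ over $k_0$ for almost all $i$. The same holds for finitely many subschemes, morphisms, line bundles and sections. We call such objects \emph{bounded} and use the same letters at both levels. Integrality, normality, regularity, Hilbert functions and intersection numbers are preserved. Every sequence of sections of a bounded line bundle on a bounded projective scheme is bounded. Counting degrees shows that a $p$-basis of $K^b$ is a $p$-basis of $K^*$, so the Cartier operators are compatible.

\section{Filtrations and the Cartier Operator}

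This section contains three general tools. The first produces valuations from filtrations. The second approximates a valuation by Abhyankar ones. The third recognises bounded function fields.

\subsection{From filtrations to valuations}

A \emph{filtration} on a $k$-domain $B$ is a function $G\colon B\to\mathbb R\cup\{\infty\}$ that vanishes on $k^\times$ and satisfies $G(0)=\infty$, $G(fg)\ge G(f)+G(g)$ and $G(f+g)\ge\min(G(f),G(g))$. Put $\widehat G(f)=\lim G(f^l)/l$. The next proof adapts Berkovich's proof that the spectrum of a Banach ring is nonempty \cite[Theorem~1.2.1]{Ber}.

\begin{lemma}\label{lem:val}
Let $B$ be a $k$-algebra with fraction field $K$, and let $G$ be a filtration with $\widehat G$ finite on $B\setminus0$. Suppose that for all large $Q$ we have $T_Q(B)\subset B$ and $G(T_Qf)\ge G(f)/Q-c$. Choose a finitely generated $B'\subset B$ with fraction field $K$, and $0\ne g_0\in B'$ such that $B'[1/g_0]$ is smooth with volume form $\eta$. Then for every nonzero $h\in B$ there is a valuation $v\ge G$ with
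$$A(\eta;v)\le c,\qquad v(hg_0)=\widehat G(hg_0).$$
\end{lemma}

\begin{proof}
If $g$ and $gJ_x$ lie in $B$, then $gJ_x=T_Q(g^{Q-1}\cdot gJ_x)$. Letting $Q\to\infty$ shows that $H=\widehat G$ satisfies
\begin{equation}\label{eq:star}
H(gJ_x)\ge H(g)-c\qquad\text{whenever } g,\ gJ_x\in B.
\end{equation}
Let $H$ be a filtration with $H=\widehat H$ satisfying \eqref{eq:star}, and let $H(b)<\infty$. The increasing limit $H_b(f)=\lim_l\bigl(H(b^lf)-lH(b)\bigr)$ is again such a filtration. The element $b$ is multiplicative for it, meaning that $H_b(bf)=H_b(b)+H_b(f)$. Elements that were multiplicative for $H$ remain so, with the same value.

Start from $\widehat G_{hg_0}$ and apply Zorn's lemma, keeping $hg_0$ multiplicative with fixed value. We obtain a semivaluation $v\ge G$ that satisfies \eqref{eq:star} and has the required value on $hg_0$.

Suppose that the prime $P=\{v=\infty\}$ is nonzero. Then $P\cap B'$ is nonzero and does not contain $g_0$. Choose \'etale coordinates $x_j\in B'$ at this prime with $x_1\in P$. Then $x_1\cdots x_nJ_x=a/b$ with $a,b\in B'\setminus P$, and $g=bx_1\cdots x_n$ violates \eqref{eq:star}. So $v$ is a valuation, and \eqref{eq:star} says that $A(\eta;v)\le c$.
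\end{proof}

\subsection{Approximation by Abhyankar valuations}

\begin{lemma}\label{lem:dense}
Let $A(\eta;v)<\infty$, and let $t$ be a tuple independent over $k$ whose values are not all zero. Let $S\subset K^\times$ be finite and $\zeta>0$. There is an Abhyankar valuation $w$ for which $t$ is independent with the same values, such that $|w-v|<\zeta$ on $S$ and $A(\eta;w)<A(\eta;v)+\zeta$.
\end{lemma}

\begin{proof}
Choose a $p$-basis $x$ with $A(\dlog x;v)<\delta$, where $\delta$ is small, and add $J_x$ to $S$. By Lemma~\ref{lem:cartier}, each term of an expansion $f=\sum a_\alpha^Qx^\alpha$ has value at least $v(f)-Q\delta$. Taking $|\beta|<Q\le p|\beta|$, we see that the Hasse derivatives satisfy
$$v(x^\beta\partial^{(\beta)}f)\ge v(f)-p|\beta|\delta .$$

Extend $v$ to an algebraic closure $\Omega$ of $K$, and let $\Omega_0\subset\Omega$ be the algebraic closure of $k(t)$. Choose $\rho\in\Omega_0$ with $p\delta<v(\rho)<2p\delta$. Taylor expansion along $x_j\mapsto x_j(1+\rho s_j)$ then embeds $K$ in the completion of $\Omega(s_1,\dots,s_n)$ for the Gauss valuation. This embedding $\iota$ satisfies $v(\iota f-f)>v(f)$ for all $f\neq0$. In particular:
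\begin{enumerate}
\item $\iota x_j=c_j(1+\rho s_j)$ with nonzero constants $c_j$;
\item $v(\iota t_j-t_j)>v(t_j)$;
\item for $f\in S$, the value $v(\iota f)$ lies in a prescribed small interval with endpoints in $v(\Omega_0^\times)$.
\end{enumerate}

Write $K=k(x)(y)$, and approximate $\iota y$ by a polynomial in $s$. If the approximation is close enough, finitely many valuation inequalities on its coefficients and on the $c_j$ guarantee that Newton's method converges to an embedding with properties (1)--(3). These inequalities are defined over $\Omega_0$. By model completeness of algebraically closed nontrivially valued fields \cite{Rob}, they have a solution in $\Omega_0$.

We obtain an embedding of $K$ in the completion of $\Omega_0(s)$. Let $w$ be the induced valuation. The image lies in a finite extension of $k(t,s)$, so $w$ is Abhyankar. The derivations $\partial/\partial s_j$ do not lower the Gauss valuation, so (1) gives $A(\dlog x;w)\le nv(\rho)$. Together with (2) and (3), this proves the lemma.
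\end{proof}

\subsection{Linear series stable under the Cartier operator}

\begin{lemma}\label{lem:bounded}
Let $r=\trdeg K/k_0$. Let $B_m\subset K$ be finite-dimensional $k_0$-subspaces generating $K$, with $1\in B_1$ and $B_mB_l\subset B_{m+l}$. Suppose that $B_1$ contains a transcendence basis $z$ of $K/k_0$. Suppose also that for some $e\in K^\times$,
$$T_Q(eB_m)\subset B_{\lceil m/Q\rceil+O(1)}\quad\text{for all large $Q$ and all $m$}.$$
Then $K=k_0(z)\cdot B_{O(1)}$.

Assume moreover that $\dim B_m=O(m^r)$ for large $m$. Then there is $C=O(1)$ such that $K/k_0$ is bounded with respect to a basis of $B_C$, and $\eta$ is bounded. There is a bounded effective Cartier divisor $\Delta$ on a bounded normal projective model such that
$$\Div f+m\Delta\ge0,\qquad v(f)\le m\bigl(A(\eta;v)+O(\|v\|)\bigr)$$
for all nonzero $f\in B_m$ with $m\geq1$ and all valuations $v$ trivial on $k_0$. Here $\|v\|$ is the maximum of $|v|$ on $B_C\setminus0$.
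\end{lemma}

\begin{proof}
We have $K=k_0(z)B_{m_0}$ for some $m_0$, and hence $K=k_0(z)^Q\cdot eB_{m_0+rQ}$. Applying the surjection $T_Q$ with $Q$ large gives the first assertion. In particular $K$ has a $p$-basis $x$ contained in $B_{O(1)}$.

Choose $C$ such that $B_C$ generates $K$ and contains $x$. We also require it to contain all $T_Q(efx^\alpha)$ with $Q$ large, $f\in B_Q$ and $0\le\alpha_j<Q$. The projective model defined by $B_C$ has bounded degree, and $\dim B_C$ is bounded by \eqref{eq:deg}. So $K/k_0$ is bounded.

Let $H$ be the hyperplane at infinity on the normalisation of this model. Put $n=\trdeg K/k$ and $J=dx/\eta$. By \eqref{eq:T},
$$\Div(efJ^{Q-1})+(n+1)QH\ge0\qquad(f\in B_Q).$$
Take $f=1$ and let $Q\to\infty$. Then $\Delta=\Div J+(n+1)H$ is effective, so $J$ and $\eta$ are bounded. For $f\in B_m$, the same inequality applied to $f^{\lfloor Q/m\rfloor}$ gives $\Div f+m\Delta\ge0$.

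Finally, some $T_Q(ef^{\lfloor Q/m\rfloor}x^\alpha)$ is a nonzero element of $B_C$. Lemma~\ref{lem:cartier} gives $v(f)/m\le A(\eta;v)+(n+1)\|v\|$ in the limit.
\end{proof}

\section{Log Discrepancies in Bounded Families}\label{sec:retract}

On a log resolution, a valuation can be retracted to a monomial one without increasing its log discrepancy. We prove the consequence of this that we need, without using a resolution.

\subsection{Statement and first reductions}

Let $K/k_0$ be bounded of transcendence degree $r$, and let $\eta$ be bounded. Let $U$ be a bounded regular affine model on which $\eta$ is a volume form. Fix bounded generators of $\cO(U)$, and let $V_m$ be the space of polynomials of degree at most $m$ in them. Let $0\ne\sigma\in\cO(U)$ and $\lambda\ge0$ satisfy $\lambda\deg\sigma=O(1)$. The function $\sigma$ need not be bounded. Put
$$\Phi(v)=A(\eta;v)+\lambda v(\sigma).$$
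In this section valuations of $K$ are trivial on $k_0$, and independence is over $k_0$.

\begin{theorem}\label{thm:retract}
Let $S\subset (K^b)^\times$ be finite, and let $v$ be a valuation with $\Phi(v)<\infty$. There are a bounded chart on which $S$ and $\eta$ are monomial, with boundary divisors $E_1,\dots,E_l$, and real numbers $a_t\ge0$ such that
$$v(f)=\sum_ta_t\ord_{E_t}f\quad(f\in S),\qquad \Phi(v)\ge\sum_ta_t\Phi(\ord_{E_t}).$$
\end{theorem}

We argue by induction on $r$, the case $r=0$ being trivial. Shrinking $U$ and enlarging $S$, we assume that $S$ is the set of generators. If $v$ vanishes on $S$, then it is centred on $U$, so $\Phi(v)\ge0$ and we take $l=0$. We therefore assume that $v(h_1)\ne0$ for some $h_1\in S$.

The \emph{complexity} of an Abhyankar valuation is the least $m$ such that $V_m$ contains $r$ independent elements.

\begin{lemma}\label{lem:reduce}
Theorem~\ref{thm:retract} holds if $v$ has complexity $O(1)$.
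\end{lemma}

\begin{proof}
The sequence $v$ defines a valuation of $K^b$ with values in the ultrapower of $\mathbb R$, and this valuation is Abhyankar. Choose a chart for it on which $S$ and $\eta$ are monomial, and put $a_t=v(x_t)$. Then $v$ is centred on the chart, and the formula for $v(f)$ holds. The $p$-basis of the chart gives $A(\eta;v)\ge\sum a_tA(\eta;\ord_{E_t})$. As $\sigma$ has poles only along the boundary, $v(\sigma)\ge\sum a_t\ord_{E_t}\sigma$.
\end{proof}

We record three properties of the spaces $V_m$. First, $\dim V_m/m^r$ is bounded above and away from zero, uniformly in $m\ge1$. Second,
\begin{equation}\label{eq:Vclosed}
T_Q(V_m)\subset V_{m/Q+O(1)}.
\end{equation}
For $Q=p$ this holds because $V_m$ is spanned over $p$-th powers of $V_{m/p}$ by a bounded finite set. The general case follows by iteration.

Third, the valuations $w$ with $w(S)\ge-c$ and $A(\eta;w)\le c$ form a compact set for each $i$. Indeed, since $U$ is regular, every nonzero $f\in\cO(U)$ satisfies $T_Q(af)=1$ for some $Q$ and some $a\in\cO(U)$. Lemma~\ref{lem:cartier} then bounds $w(f)$ from above. If $f$ is bounded and $c=O(1)$, this bound is $O(1)$.

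\subsection{A gap in the degrees of independent elements}

Suppose that a new independent element first appears in very high degree. The field of leading terms is then bounded over a larger ground field, and the inductive hypothesis applies to it.

\begin{lemma}\label{lem:gap}
Let $w$ be Abhyankar, and let $h_1,\dots,h_j\in V_D$ be independent, with $1\le j<r$ and $D\ge1$. Let $M$ be minimal such that $(h,z)$ is independent for some $z\in V_M$, and fix such a $z$. Suppose that $D=o(M)$ and that $w$ has complexity $O(M)$. Let $k_1\subset\wt K$ be the field generated by the leading terms of $V_{M-1}$.
\begin{enumerate}
\item There is a multiple $u$ of a divisorial valuation of $\wt K/k_1$ with $A(\wt\eta;u)\le0$ and $u(\wt z)<0$.
\item Suppose that $\lambda>0$ and that $w$ minimises $\Phi$ among valuations with the same values on $S$. Then $\wt\sigma$ is algebraic over $k_1$.
\end{enumerate}
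\end{lemma}

\begin{proof}
Let $\wt V_m$ be the span of the leading terms of $V_m$. It has the same dimension as $V_m$. Put $B_m=k_1\wt V_m$ and $B=\bigcup B_m$.

The field $k_1$ is finite over $k_0(\wt h)$, and is spanned over it by elements of some $\wt V_{m_0}$. Hence $B_m\subset k_1^Q\wt V_{m+m_0+jDQ}$. By \eqref{eq:Vclosed}, for large $Q$,
\begin{equation}\label{eq:Bclosed}
\wt T_Q(B_m)\subset B_{m/Q+c},\qquad\text{where } 0<c=O(D)=o(M).
\end{equation}
Next,
$$\dim_{k_1}B_m\cdot\dim_{k_0}(\wt V_{M-1})^{\lfloor m/M\rfloor}\le\dim_{k_0}V_{2m}.$$
By \eqref{eq:deg}, the space $\wt V_{M-1}$ defines a variety of dimension $j$ and degree at least $M^r/O(1)$. So $\dim_{k_1}B_m=O((m/M)^{r-j})$ for large $m$.

Apply Lemma~\ref{lem:bounded} to the spaces $B_{mM'}$, where $M'$ is the complexity of $w$. It shows that $\wt K/k_1$, $\wt\eta$ and $\wt z$ are bounded, and that
\begin{equation}\label{eq:poles}
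\Div f+(m/M)\Delta\ge0\qquad(0\ne f\in B_m).
\end{equation}
This effective divisor has degree $O(m/M)$. Hence $|\ord_Ef|=O(m/M)$ for every bounded prime divisor $E$. By induction, Theorem~\ref{thm:retract} holds for $\wt K/k_1$ on an affine model disjoint from $\Delta$.

Let $G(f)=-\min\{m:f\in B_m\}$, and choose $g_0$ as in Lemma~\ref{lem:val}. For $f\in B$ transcendental over $k_1$, put
$$d(f)=\liminf_N\bigl(-\widehat G(f^Ng_0)/N\bigr).$$
By \eqref{eq:poles}, $\Div f+(d(f)/M)\Delta\ge0$. Since $f$ has a pole, $M=O(d(f))$. Apply Lemma~\ref{lem:val} with $h=f^N$ and $N$ large, using \eqref{eq:Bclosed}. We obtain a valuation $u_0$ of $\wt K/k_1$ with
\begin{equation}\label{eq:u0}
A(\wt\eta;u_0)\le c,\qquad u_0(f)\le-d(f)/2.
\end{equation}

(1) Take $f=\wt z$, and apply Theorem~\ref{thm:retract} to $u_0$ with $\lambda=0$. On the weights of the resulting chart, $A(\wt\eta;\cdot)$ and the value of $\wt z$ are integral linear forms $\alpha$ and $\beta$ that do not depend on $i$. By \eqref{eq:u0} and $c=o(d(f))$, the infimum of $\alpha$ on the rational polyhedron $\{a\ge0,\ \beta(a)=-1\}$ is at most $0$. So there is an integral weight with $\alpha\le0$ and $\beta<0$. Let $u$ be its monomial valuation.

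(2) The leading terms of $S$ lie in $k_1$. Thus Lemma~\ref{lem:perturb} and minimality give
\begin{equation}\label{eq:min}
A(\wt\eta;\ord_E)+\lambda\ord_E\wt\sigma\ge0
\end{equation}
for every prime divisor $E$ of $\wt K/k_1$. For bounded $E$ the second term is $O(1/M)$, so the integer $A(\wt\eta;\ord_E)$ is nonnegative.

Suppose that $f=\wt\sigma$ is transcendental, and put $\lambda'=4c/d(f)$. The poles of $f$, multiplied by $\lambda'$, are at most $o(1)\Delta$. So Theorem~\ref{thm:retract} applies to $A(\wt\eta;u)+\lambda'u(f)$, which is negative at $u_0$. It gives a bounded $E$ with $A(\wt\eta;\ord_E)+\lambda'\ord_Ef<0$. Here $\lambda'\ord_Ef\ge-o(1)$. Therefore $A(\wt\eta;\ord_E)=0$ and $\ord_Ef<0$, contradicting \eqref{eq:min}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:retract}}

We prove two statements by descending induction on $j=r,\dots,1$. Both concern a valuation $w$ with $\Phi(w)<\infty$ and an independent tuple $h=(h_1,\dots,h_j)$ with $w(h_1)\ne0$. Call $w'$ \emph{admissible} if it agrees with $w$ on $S$ and on $h$, if $h$ is independent for $w'$, and if $\Phi(w')\le\Phi(w)$.

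\begin{itemize}
\item[$(a_j)$] For a single function field of relative dimension $r$ and any finite set $S$, there is an admissible Abhyankar valuation.
\item[$(b_j)$] Let $w$ be Abhyankar and $h\subset V_D$. Suppose that $\lambda=0$, or that $w$ minimises $\Phi$ among valuations with the same values on $S$. Then there is an admissible valuation of complexity $O(D)$.
\end{itemize}
Both are trivial for $j=r$. Let $j<r$.

\emph{Proof of $(b_j)$.} Let $M$ be minimal such that $(h,z)$ is independent for some $z\in V_M$ and some admissible valuation. Fix such a $z$. The admissible valuations for which $(h,z)$ is independent form a compact set. Choose $w'$ in it with $w'(z)$ minimal. By $(a_{j+1})$ and $(b_{j+1})$, we may assume that $w'$ is Abhyankar of complexity $O(M+D)$.

If $M=O(D)$ we are done. Otherwise Lemma~\ref{lem:gap} applies to $w'$. Perturb $w'$ by the valuation $u$ found there, using Lemma~\ref{lem:perturb} with $t$ consisting of $h$ and a transcendence basis of $k_0/k$. The result is trivial on $k_0$, and $(h,z)$ remains independent. The values on $S$ and $h$ do not change, and neither does the value on $\sigma$ if $\lambda>0$. The log discrepancy does not increase, while the value of $z$ decreases. This contradicts the choice of $w'$.

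\emph{Proof of $(a_j)$.} Adding $\sigma$ to $S$, we may assume $\lambda=0$. Lemma~\ref{lem:dense}, with the same $t$, gives Abhyankar valuations $w_i$ for which $h$ is independent. They converge to $w$ on $S\cup h$, and $\limsup A(\eta;w_i)\le A(\eta;w)$. By $(b_j)$ for the constant family $K/k_0$, we may assume that they have bounded complexity.

By the third property above, $\lim w_i$ is a real valuation of $K^b=K\cdot k_0^*$. It has $r$ independent elements, and they lie in $K\cdot k_0'$ for some finitely generated extension $k_0'/k_0$. Its restriction to $K$ is therefore Abhyankar. This restriction is admissible by lower semicontinuity.

\emph{Conclusion.} By compactness and $(a_1)$, some Abhyankar valuation minimises $\Phi$ among those that agree with $v$ on $S$. By $(b_1)$ we can choose it of complexity $O(1)$. Lemma~\ref{lem:reduce} finishes the proof.\qed

\section{Uniform Birationality and an Izumi Inequality}\label{sec:bir}

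Let $X$ be a sequence of $\varepsilon$-lc projective varieties of dimension $n$ with $K_X$ ample, and let $K=k(X)$. No bound on the volume is needed in this section. We first find a fibration whose generic fibre is bounded for a suitable multiple $MK_X$, and then show that $M$ is bounded.

\subsection{The pluricanonical ring}

Choose $\eta\in\omega_K$, and put $K_X=\Div\eta$ and $R_m=H^0(X,mK_X)\subset K$. The Cartier operator gives
\begin{equation}\label{eq:Rclosed}
T_Q(R_{Qm+1})\subset R_{m+1}.
\end{equation}
Let $M\ge1$ be minimal such that $R_m$ spans $K$ over $K^p$ for all $m\ge M$.

Take $\eta$ to be the square of a regular $M$-canonical form divided by a regular $(2M-1)$-canonical form. Then there is $0\ne g\in R_M$ with $g^2\in R_{2M-1}$. Choose $b\neq0$ with $bg\in R_{M+1}$, and put
$$B_m=g^{-m}R_{mM},\qquad D=\Div g+MK_X\ge0.$$
Then $b\in B_3$, and
\begin{equation}\label{eq:KD}
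-D-\Div b\le K_X\le 2D.
\end{equation}
For $f\in B_m$ and $a=\lceil m/Q\rceil+1$, we have $bfg^{aQ}\in R_{aQM+1}$. Apply \eqref{eq:Rclosed} and multiply by $g^2$. This gives
\begin{equation}\label{eq:B}
T_Q(bB_m)\subset B_{\lceil m/Q\rceil+3}.
\end{equation}
The space $B_1$ contains a $p$-basis $x_1,\dots,x_n$. By the first part of Lemma~\ref{lem:bounded}, $K=k(x_1,\dots,x_{n+1})$ for some $x_{n+1}\in B_{O(1)}$.

\subsection{A fibration with bounded generic fibre}

\begin{proposition}\label{prop:fib}
There are a finite separable extension $K'/K$ and a subfield $k_0\subset K'$, with $K'=Kk_0$ and $r=\trdeg K'/k_0$, such that:
\begin{enumerate}
\item $\dim_{k_0}k_0B_m=O(m^r)$ for large $m$;
\item there is $\delta=o(1)$ such that, for all large $Q$, some $c_Q\ne0$ satisfies $c_Qk_0\subset k_0^QB_{\lfloor\delta Q\rfloor}$.
\end{enumerate}
If $r=0$, then $k_0=K'=K$.
\end{proposition}

\begin{proof}
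\emph{Step 1: widths.} Let $\kappa$ be a separable closure of $K$, and let $k_0$ be either $\kappa$ or a function field inside it. Choose a $p$-basis $h$ of $k_0$, and put $y_j=h_j\otimes1-1\otimes h_j$. Completion along the kernel of multiplication embeds $B_m\otimes_kk_0$ in $(Kk_0)[[y]]$. Order the monomials by total degree and then lexicographically, and take the least monomial as the leading one. Leading coefficients lie in $k_0B_m$.

Let $\epsilon_j(k_0)$ be the supremum of $a_j/m$ over all $m$ and all leading exponents $a$ of $B_m\otimes k_0$. The Hasse derivatives of the second factor act as those of $y$, up to sign. So if $a$ is a leading exponent in degree $m$, then so is each $a_je_j$, where $e_j$ is the $j$-th unit vector.

For $k_0=\kappa$ take $h=x$, and write $\epsilon_j=\epsilon_j(\kappa)\ge1$. We are then expanding at the tautological point $\xi\in X(\kappa)$. Counting exponents gives $(MK_X)^n\le n!\prod\epsilon_j$. Let $I$ be the set of $j$ for which $\epsilon_j$ is unbounded, and put $d=|I|$ and $r=n-d$. If $d=0$, we take $k_0=k$. Assume $d>0$.

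\emph{Step 2: a subvariety of bounded degree.} Degrees are taken with respect to $MK_X$. For a sufficiently divisible $l$ and each $j\in I$, choose $\sigma_j\in B_l\otimes\kappa$ with leading exponent $a_je_j$, where $a_j\ge l\epsilon_j/2$. The lowest forms of the $\sigma_j$ are a regular sequence. So near $\xi$ they cut out a cycle $\sum\mu_\Gamma \Gamma$ of dimension $r$ with
$$\sum\mu_\Gamma\mult_\xi \Gamma=\prod_{j\in I} a_j,\qquad \sum\mu_\Gamma\deg \Gamma\le l^d(MK_X)^n.$$
Hence some component $\Gamma$, integral over $\kappa$, has $\deg \Gamma=O(\mult_\xi \Gamma)$.

If $r>0$ and $\sigma\in B_m\otimes\kappa$ does not vanish on $\Gamma$, then cutting with $r-1$ general combinations of the $y_j$ gives
\begin{equation}\label{eq:bezout}
\mult_\xi\sigma\cdot\mult_\xi \Gamma\le m\deg \Gamma.
\end{equation}
So, for any $r$, there is $C=O(1)$ such that elements of $B_{n+4}\otimes\kappa$ with multiplicity at least $C$ vanish on $\Gamma$.

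Choose $Q$ with $C+n\le a_j/Q<p(C+n)$. Then $Q\ge l$. By \eqref{eq:T} and \eqref{eq:B} we can write
$$b\,(dx/\eta)^{Q-1}\sigma_j=\sum_{0\le\alpha_t,\beta_t<Q}f_{\alpha\beta}^Q\,y^\alpha(1\otimes x)^\beta,\qquad f_{\alpha\beta}\in B_{n+4}\otimes\kappa.$$
The lowest forms of these terms cannot cancel, so $\mult_\xi f_{\alpha\beta}\ge a_j/Q-n\ge C$. Thus $\sigma_j$ vanishes to order at least $Q$ along $\Gamma$. It follows that $\prod a_j=O(\mu_\Gamma)$. Therefore $\mult_\xi \Gamma$ and $\deg \Gamma$ are $O(1)$.

\emph{Step 3: the field $k_0$.} Choose $r$ of the functions $x_1,\dots,x_{n+1}$ that are algebraically independent on $\Gamma$, and call this tuple $x'$. On $\Gamma$, each remaining $x_j$ satisfies an irreducible relation $P_j(x',x_j)=0$ over $\kappa$ of bounded degree. Normalise one coefficient of each $P_j$ to be $1$, and let $k_0$ be generated by all their coefficients. The variety $\overline \Gamma=(\Gamma_{\overline\kappa})_{\rm red}$ is defined over an algebraically closed field if and only if that field contains $k_0$.

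The generic point $\xi'$ of $\overline \Gamma$ lies over the generic point of $X$, and so defines a second copy $K_1$ of $K$. Transport the $\sigma_j$ from $\xi$ to $\xi'$. We get sections defined over $\overline{K_1}$ whose zero locus has dimension $r$ at $\xi'$. They vanish on $\overline \Gamma$ by \eqref{eq:bezout} at $\xi'$, since $a_j/l$ is unbounded. So $\overline \Gamma$ is a component of their zero locus, and $k_0\subset\overline{K_1}$.

Since $\trdeg k_0K_1/k_0=r$, we get $\trdeg k_0/k=d$. Hence $K'=Kk_0$ has transcendence degree $r$ over $k_0$. The closure of $\xi$ in $X_{k_0}$ has function field $K'$, and its geometric components are conjugates of $\overline \Gamma$. Their number, with multiplicities, is at most $[K':k_0(x')]\le\prod\deg P_j$. This proves (1).

\emph{Step 4: the widths for $k_0$ are unbounded.} Fix a real number $\Lambda\ge1$. By Step 1, for large $m$ the leading exponents of $B_m\otimes\kappa$ include all $a$ with $a_j\le\Lambda m$ for $j\in I$ and $a_j\le m/2n$ otherwise. So vanishing to order greater than $n\Lambda m$ imposes at least $\Lambda^dm^n/(2n)^r$ conditions.

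Vanishing to this order in $B_m\otimes k_0$ is a stronger requirement. By (1), it imposes at most
$$O(m^r)\prod_{j=1}^d\bigl(1+m\min(n\Lambda,\epsilon_j(k_0))\bigr)$$
conditions. As $\Lambda$ is arbitrary, every $\epsilon_j(k_0)$ is unbounded.

Each $e_j$ is a leading exponent in some degree. Taking products, we find $\delta=o(1)$ such that $(Q-1)\mathbf1$ is a leading exponent of $B_{\lfloor\delta Q\rfloor}\otimes k_0$ for all large $Q$. Every later monomial lies in $(y_1^Q,\dots,y_d^Q)$. So the corresponding element maps to
$$c_Q\,y^{(Q-1)\mathbf1}=\sum_{0\le\beta_j<Q}c_Qh^\beta\otimes h^{(Q-1)\mathbf1-\beta}\in K'\otimes_{k_0^Q}k_0$$
for some $c_Q\ne0$. Hence every $c_Qh^\beta$ lies in $k_0^QB_{\lfloor\delta Q\rfloor}$. This proves (2).
\end{proof}

\subsection{The Izumi inequality}

Let $k_0\subset K'$ be any fields with properties (1) and (2). For a valuation $v$ of $K'$, put $A_X(v)=A(\eta;v)-v(K_X)$. Since $K'/K$ is separable and $X$ is $\varepsilon$-lc, $A_X(\ord_E)\ge\varepsilon$ for every prime divisor $E$ of $K'$.

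\begin{proposition}\label{prop:izumi}
The extension $K'/k_0$ and the form $\eta$ are bounded. There is a bounded divisor $\Delta$ with $v(D)\le v(\Delta)$ for all valuations $v$ of $K'/k_0$. For such $v$ and each bounded function $f\neq0$, we have $|v(f)|=O(A_X(v))$. Moreover,
\begin{equation}\label{eq:izumi}
0\le v(f)+m\,v(K_X)\le O(m/M)\,A_X(v)\qquad(0\ne f\in k_0R_m).
\end{equation}
\end{proposition}

\begin{proof}
For suitable $\alpha$ with $0\le\alpha_j<Q/p$, the set $T_{Q/p}(bx^\alpha c_Qk_0)$ is a nonzero $k_0$-subspace of $k_0^pB_{O(1)}$. So there is $c\ne0$ with $ck_0\subset k_0^pB_{O(1)}$. Iterating gives $c^Qk_0B_m\subset k_0^QB_{m+O(Q)}$. By \eqref{eq:B}, Lemma~\ref{lem:bounded} applies to the spaces $k_0B_m$, the form $\eta/c$ and $e=bc$. It shows that $c$, $b$ and $\eta$ are bounded. Since $D$ is ample, $v(D)$ is the supremum of $-v(f)/m$ over all $m$ and $f\in B_m$. Thus $v(D)\le v(\Delta)$.

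Given $v$ with $A_X(v)<\infty$, choose $l$ and $\sigma\in R_l$ with $v(\sigma)=-l\,v(K_X)$. By \eqref{eq:KD}, the poles of $\sigma$ are at most $2l\Delta$. So Theorem~\ref{thm:retract} applies with $\lambda=1/l$. Here $\Phi\ge A_X$, with equality at $v$. Hence $A_X(v)\ge\varepsilon\sum a_t$, whereas $|v(f)|=O(\sum a_t)$ for $f\in S$.

This proves the bound for bounded functions. It follows that $\|v\|$, $v(\Delta)$ and $A(\eta/c;v)$ are at most $O(A_X(v))$. To get \eqref{eq:izumi}, apply the last inequality of Lemma~\ref{lem:bounded} to $f^M/g^m\in k_0B_m$.
\end{proof}

\subsection{Bounding $M$}

Let $F$ be the normalisation of the closure of $\Spec K'$ in $X_{k_0}$. The pullback of $K_X$ is an ample $\mathbb Q$-divisor on $F$.

\begin{lemma}\label{lem:denom}
Let $E$ be a prime divisor on $F$, and let $d$ be the denominator of $\ell=\ord_E(K_X)$. Then $\varepsilon\le A_X(\ord_E)\le2/d$.
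\end{lemma}

\begin{proof}
Put $a=A(\eta;\ord_E)$, $m_Q=M\lfloor\delta Q\rfloor$ and $c_Q'=c_Qg^{\lfloor\delta Q\rfloor}\in k_0R_{m_Q}$. By \eqref{eq:izumi},
$$\ord_Ec'_Q+m_Q\ell\le\rho Q,\qquad\text{where }\rho=O(\delta)A_X(\ord_E).$$
Fix a large $m$ with $(m+1)\ell\equiv-1/d\pmod{\mathbb Z}$, and put $l=Qm+1-m_Q$. By \eqref{eq:Rclosed},
$$T_Q(c'_Qk_0R_l)\subset k_0R_{m+1}.$$

The section ring of $K_X|_F$ is the normalisation of $\bigoplus k_0R_l$. Since $m$ is large, its part of degree $l$ spans $\{\ord_E\ge-l\ell\}$ over $\cO_{F,E}^Q$. Multiply by a fixed element of the conductor. We find that the span of $c'_Qk_0R_l$ contains $\{\ord_E\ge j\}$, where $\limsup_Qj/Q\le\rho-m\ell$.

The operator $T_Q$ maps this set onto $\{\ord_E\ge\lceil(j+a)/Q\rceil-a\}$. Hence
$$\lceil(j+a)/Q\rceil-a+(m+1)\ell\ge0.$$
The left side is congruent to $-1/d$, so it is at least $1-1/d$. Letting $Q\to\infty$ gives $A_X(\ord_E)=a-\ell\le1/d+\rho$. The lemma follows because $\delta=o(1)$.
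\end{proof}

\begin{theorem}\label{thm:M}
We have $M=O(1)$.
\end{theorem}

\begin{proof}
Take $k_0$ from Proposition~\ref{prop:fib}. If $r=0$, then $K=K^QR_l$ for all $l\ge\delta MQ+M$. Apply $T_{Q/p}$ with $Q$ large. This gives $K=K^pR_{m+1}$ for all $m>p\delta M$. So $M\le p\delta M+2$, and $M$ is bounded.

Suppose that $r>0$ and that $M$ is unbounded. By de Jong's theorem \cite{dJ}, the bounded model of $K'/k_0$ has a bounded regular projective alteration $W'$. Let $\Sigma$ be the reduced support of $\Delta$ and $\Div b$ on $W'$. Let $P$ and $D'$ be the $\mathbb Q$-divisors on $W'$ whose coefficients are the values of $K_X$ and of $D$.

By \eqref{eq:KD}, $P$ is supported on $\Sigma$ and has bounded coefficients. Moreover $MP=D'-\Div g$ and $0\le D'\le\Delta$. So the limit $P_\infty$ of $P$ is a numerically trivial $\mathbb R$-divisor on $W'$. For every valuation $w$ trivial on $k_0$ we have
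$$|w(P)-w(K_X)|=|w(D')-w(D)|/M\le w(\Delta)/M.$$

The numerically trivial divisors supported on $\Sigma$ form a rational subspace. Fix $\zeta>0$. Dirichlet's theorem gives an integer $q\ge1$ and an integral numerically trivial divisor $P'$ with $-\zeta\Sigma\le qP_\infty-P'\le\zeta\Sigma$. Numerical triviality is detected by two intersection numbers, by the Hodge index theorem. So $P'$ is numerically trivial for almost all $i$.

Let $Z$ be a normal projective model of $k_0(W')$ dominating $W'$ and $F$. Let $E'\subset Z$ be a prime divisor that is not contracted on $F$. Its ramification index over $F$ is bounded. By Lemma~\ref{lem:denom} and Proposition~\ref{prop:izumi}, $\ord_{E'}\Sigma=O(1)$. So the coefficient of $qK_X-P'$ along $E'$ is $O(\zeta)+o(1)$, with a constant independent of $\zeta$. Its denominator is at most $2/\varepsilon$, so it vanishes if $\zeta$ is small.

Therefore $qK_X^r=P'\cdot K_X^{r-1}=0$ on $Z$. This contradicts the ampleness of $K_X|_F$.
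\end{proof}

\section{A Bounded Model and Its Fibres}\label{sec:model}

Assume now that $K_X^n\le v_0$. By Theorem~\ref{thm:M}, the fields $k_0=k$ and $K'=K$ have properties (1) and (2) of Proposition~\ref{prop:fib}. So $K/k$ is bounded, $R_m$ is bounded for each fixed $m$, and \eqref{eq:izumi} holds for all valuations of $K$. Also $K_X^n\ge M^{-n}$. We use these facts to study the cone over $X$.

\subsection{Limits of fat points on the cone}

Let $R=\bigoplus R_m\tau^m$ and $Y=\Spec R$. In this section $T_Q$ is the operator of the form $\theta=\tau^{-1}\eta\wedge\dlog\tau$. It sends degree $Qm+1$ to degree $m+1$ and kills the other degrees. By \eqref{eq:Rclosed} it preserves $R$.

Let $u\ge0$ be a valuation on $R$ with $A(\theta;u)\le n+1$, and suppose that $u(f)\le\deg f$ for some homogeneous $f$ of positive degree. Put $w=u|_K$ and $c=u(\tau)-w(K_X)$. Then $0\le c\le1$. Using $p$-bases that contain $\tau$, we get $A_X(w)\le n+1+c$. So \eqref{eq:izumi} gives $C_1=O(1)$ with
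\begin{equation}\label{eq:cone}
u(s)\le C_1\deg s\qquad\text{for all nonzero homogeneous }s\in R.
\end{equation}

Let $\ft$ be the test ideal of $(R,T_p)$. It is homogeneous, and it is the unit ideal on the smooth locus. For every $g_0\ne0$ and all sufficiently small $\zeta>0$,
\begin{equation}\label{eq:test}
T_Q(g_0^{\lceil\zeta Q\rceil}\ft)=\ft=T_Q(\ft)\qquad\text{for large }Q;
\end{equation}
see \cite{BSTZ}.

An \emph{arc} is a $k[[t]]$-point $y$ of $Y$ whose generic point lies in the smooth locus. Let $\mathfrak o$ be the perfection of $k[[t]]$. Let $I_\lambda(y)\subset R\otimes\mathfrak o$ be the ideal of elements vanishing to order at least $\lambda$ at the generic point of $y$. Let $\fa_\lambda(y)\subset R$ be its reduction modulo the maximal ideal $\fm_{\mathfrak o}$. By flatness, $\fa_\lambda(y)$ has colength $\binom{\lambda+n}{n+1}$. A local computation at a smooth point gives
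\begin{equation}\label{eq:fat}
T_Q(I_\lambda(y))\subset I_{\lceil\lambda/Q\rceil-(n+1)}(y).
\end{equation}
The same inclusion holds for the ideals $\fa_\lambda(y)$.

Let $\fm$ be the maximal ideal of $y(0)$, so that $\fm^\lambda\subset\fa_\lambda(y)$. If $0\ne f\in\fa_\lambda(y)$, then $(f^l,\fm^{l\lambda})\subset\fa_{l\lambda}(y)$. Comparing colengths as $l\to\infty$ gives
\begin{equation}\label{eq:linear}
\lambda\le(n+1)\,e(R_\fm/f)\le c_\fm\, w_\fm(f).
\end{equation}
Here $w_\fm$ is a Rees valuation of $\fm$. The constant $c_\fm$ exists by Rees's degree formula and his form of Izumi's theorem \cite{Ree}. We do not need it to be uniform.

\begin{proposition}\label{prop:sep}
For every fixed $j\ge1$ there is $C(j)=O(1)$ with the following property. Let $y,y'$ be arcs with $y(0)\ne y'(0)$. Then some element of $\ft_{\le C(j)}\otimes\mathfrak o$ lies in $I_j(y)$ and has a value at $y'$ that generates the ideal $y'^*\ft$.
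\end{proposition}

\begin{proof}
Let $I_\lambda=I_\lambda(y)\cap I_\lambda(y')$. Let $\fb_\lambda$ be the ideal of top-degree forms of its reduction. The ideals $\fb_\lambda$ are homogeneous of colength $2\binom{\lambda+n}{n+1}$, and they satisfy \eqref{eq:fat}. They define a filtration $G$, and $\widehat G$ is finite by the argument for \eqref{eq:linear}. Choose a homogeneous $g_0$ as in Lemma~\ref{lem:val}.

We claim that there is $c>0$, independent of $i$, $y$ and $y'$, such that
\begin{equation}\label{eq:lower}
\widehat G(f^Ng_0)\ge cN\deg f
\end{equation}
for all homogeneous $f$ of positive degree and all $N$. Lemma~\ref{lem:val} gives $u\ge G$ with $A(\theta;u)\le n+1$ and $u(f^Ng_0)=\widehat G(f^Ng_0)$. Suppose that $u(f)\le\gamma\deg f$ with $0<\gamma\le1$. By \eqref{eq:cone}, the space $f^aR_m\tau^m$ meets $\fb_\lambda$ trivially whenever $m\le\lambda/2C_1$ and $a\deg f<\lambda/2\gamma$.

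Let $m$ run through the $\deg f$ largest allowed values. We obtain at least $\lambda/2\gamma$ such spaces, in distinct degrees. Comparing with the colength as $\lambda\to\infty$ gives
$$\frac{K_X^n}{2\gamma\,n!\,(2C_1)^n}\le\frac2{(n+1)!}.$$
So $\gamma$ is bounded away from zero, and \eqref{eq:lower} follows.

Apply \eqref{eq:lower} with large $N$ to finitely many homogeneous generators of $R$. We find $C=O(1)$, depending on $j$, with the following property. For each $\zeta>0$ and all large $Q$, every homogeneous element of degree at least $CQ$ is multiplied into $\fb_{(n+1+j)Q}$ by $g_0^{\lceil\zeta Q\rceil}$. By \eqref{eq:test}, for $m>C+3$ the space $\ft_m$ is then spanned by elements $T_Q(sf)$, where $s\in\ft$ and $f\in\fb_{(n+1+j)Q}$ are homogeneous.

Choose $f'\in I_{(n+1+j)Q}$ whose reduction has top form $f$. Then $T_Q(sf')$ lies in $(\ft\otimes\mathfrak o)\cap I_j$. It is congruent to $T_Q(sf)$ modulo $\ft_{<m}+\ft\otimes\fm_{\mathfrak o}$. By induction on $m$ and Nakayama's lemma, $\ft_{\le C+3}\otimes\mathfrak o$ and $\ft\otimes\mathfrak o$ have the same image modulo $I_j$. The proposition follows, since $I_j(y)$ and $I_j(y')$ are comaximal.
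\end{proof}

\subsection{A bounded variety dominating $X$}

\begin{proposition}\label{prop:W}
There is a bounded normal projective model $W$ of $K$ such that $\pi\colon W\to X$ is a morphism and $N=\pi^*K_X$ is a bounded $\mathbb Q$-Cartier divisor.
\end{proposition}

\begin{proof}
Choose a bounded model $W$ on which each nonzero $\ft_m$ with $m\le C(1)$, viewed as a subspace of $K$, generates an invertible sheaf $\cO(D_m)$. Let $N_1,N_2,\dots$ be the divisors $(D_m-D_{m'})/(m-m')$ with $m\ne m'$. After a bounded blowup and normalisation, each $N_a-N_{a'}$ is locally either effective or anti-effective.

For each $i$, take a normal projective model $Z$ dominating $W$ and $X$ on which the same holds for each $K_X-N_a$. Let $\gamma$ be a general formal curve through a closed point of $Z$. After a ramified base change it lifts to an arc $y$ that avoids the vertex. Choose $c\in k^\times$ such that $y'=c\cdot y$ has a different centre.

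Let $e_m=m\,\gamma(K_X)-\gamma(D_m)$. The image of $\ft_m\otimes\mathfrak o$ under evaluation at $(y,y')$ is generated by $t^{e_m}(1,c^m)$. By Proposition~\ref{prop:sep}, the minimum of the $e_m$ with $m\le C(1)$ is attained at least twice. So $\gamma(K_X)=\gamma(N_a)$ for some $a$, and $K_X=N_a$ near the chosen point.

Thus the open sets $Z_a$ on which $K_X=N_a$ cover $Z$. If $Z_a\cap Z_{a'}$ meets the fibre over a point of $W$, then $N_a=N_{a'}$ near that point. The fibres are connected, so $K_X$ is the pullback of a divisor $N$ on $W$ that locally equals one of the $N_a$. There are finitely many such divisors, so $N$ is bounded. Curves contracted by $Z\to W$ are $K_X$-trivial, and hence $W\dashrightarrow X$ is a morphism.
\end{proof}

\subsection{The fibres}

Let $\wt W=\Spec_W\bigoplus_{m\in\mathbb Z}\cO_W(\lfloor mN\rfloor)$. It is bounded, and it is proper and birational over the complement $Y^\circ$ of the vertex in $Y$. The next proof uses the midpoint of two filtrations, as in \cite{XZ}.

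\begin{proposition}\label{prop:relation}
The closed subset $\wt W\times_{Y^\circ}\wt W$ of $\wt W\times\wt W$ is bounded.
\end{proposition}

\begin{proof}
Fix $j>2C_1C(1)$, and let $V=\ft_{\le C}$ with $C=\max(C(1),C(j))$. On a bounded dense open subset of $\wt W$, the map to $Y$ is an open immersion into the smooth locus. After shrinking this subset, assign to each of its points the subspace of $V$ vanishing there to order $j$ and the hyperplane of $V$ vanishing there. This defines a morphism to a product of Grassmannians. Let $Z$ be the closure of its graph over $\wt W$. It is bounded, and it is proper over $Y^\circ$.

Each $z\in Z$ has a subspace $V_z$ and a hyperplane $H_z$. Write $z\prec z'$ if $V_z\subset H_{z'}$. It suffices to show that $z_1$ and $z_2$ have the same image in $Y$ if and only if $z_1\prec z'$ and $z_2\prec z'$ for some $z'$. Indeed, this condition is bounded and constructible.

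If $z$ and $z'$ have different images, apply Proposition~\ref{prop:sep} to general arcs through them. The reduction of the resulting element lies in $V_z\setminus H_{z'}$. This proves one implication.

Conversely, let $y_1,y_2$ be general arcs through $z_1,z_2$, with the same centre in $Y^\circ$. The ideals
$$\sum_{a+a'\ge2\lambda}\fa_a(y_1)\cap\fa_{a'}(y_2)$$
define a filtration $G$. By \eqref{eq:linear}, $G\le c_\fm w_\fm$. So \eqref{eq:fat} and Lemma~\ref{lem:val} give a valuation $u\ge G$ with $A(\theta;u)\le n+1$. Its centre is the common centre of the arcs.

By \eqref{eq:cone}, $u(V)\le C_1C(1)<j/2$. On the other hand $V_{z_1}\subset\fa_j(y_1)$ and $V_{z_2}\subset\fa_j(y_2)$, so $u\ge j/2$ on both subspaces. Any closed point $z'$ of the centre of $u$ on $Z$ therefore satisfies $z_1\prec z'$ and $z_2\prec z'$.
\end{proof}

\section{Proof of the Boundedness Theorem}

It remains to show that $N$ is semiample on $W$ over the ultraproduct $k^*$. We use the following consequence of Frobenius. Suppose that a set-theoretic section of a line bundle on a reduced scheme of finite type has a graph that is closed and proper over the base. The projection from the graph is then a finite universal homeomorphism. So some $p$-power of the section is regular.

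\begin{proposition}\label{prop:semiample}
The divisor $N$ is semiample over $k^*$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:relation}, the equivalence relation $E=(W\times_XW)_{\rm red}$ is bounded. The stabilisers in $k^\times$ of the points of $Y^\circ$ are finite fibres of a bounded family, so they have bounded order. Let $L$ be a fixed Cartier multiple of $N$ such that the multiplier is divisible by all these orders.

The relation of Proposition~\ref{prop:relation} now identifies the fibres of $\cO(L)$ at equivalent points. Its graph is closed and finite over $E$. Replacing $L$ by a $p$-power multiple, we may assume that these identifications form an isomorphism of line bundles on $E$. Call a section over a reduced, closed, saturated subset $T\subset W$ \emph{invariant} if it is compatible with them.

We show by Noetherian induction over $k^*$ that the invariant sections of positive multiples of $L$ have no common zero on $T$.

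Cut suitable components of $T$ by general hyperplanes. We obtain a bounded reduced $T'\subset T$ whose components map generically finitely onto those of $\pi(T)$, one onto each. Then $L$ is big on every component of $T'$. Write $aL|_{T'}\sim H+D_0$, with $H$ ample and $D_0$ effective Cartier. Consider the following subsets of $T'$:
\begin{enumerate}
\item the support of $D_0$;
\item the points that are equivalent to points of two different components;
\item the points where the number of equivalent points of $T'$ is not the generic number for that component;
\item the points where the diagonal meets the closure of its complement in $E\cap(T'\times T')$.
\end{enumerate}
They are bounded, constructible and nowhere dense. Let $T_0$ be the saturation of the closure of their union. It is a proper closed subset of $T$.

Let $s_0$ be an invariant section on $T_0$, possibly zero. Let $\mathcal I$ be the ideal of $(T'\cap T_0)_{\rm red}$ in $T'$. By Fujita's vanishing theorem \cite{Fuj}, for a large $j$ and all $l\ge aj$ the sheaf $\mathcal I(lL-jD_0)$ is globally generated and has no $H^1$. A high $p$-power of $s_0$ extends to the subscheme defined by $\mathcal I(-jD_0)$. So, after replacing $s_0$ by this power, it extends from $T'\cap T_0$ to a section $s'$ on $T'$. We can choose $s'$ to be nonzero on any given finite subset of $T'\setminus T_0$.

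For $x\in T\setminus T_0$, let $d_x$ be the number of points of $T'$ equivalent to $x$. Let $d$ be a common multiple of these numbers. Define
$$s(x)=\prod_{x'\in T',\ x'\sim x}s'(x')^{d/d_x}\quad(x\notin T_0),\qquad s(x)=s_0(x)^d\quad(x\in T_0).$$
The graph of $s$ is constructible. We check the valuative criterion for a specialisation from outside $T_0$. If the special point lies in $T_0$, every factor specialises to the value of $s_0$. Otherwise, conditions (2)--(4) show that the points $x'$ specialise bijectively.

So the graph is closed and proper over $T$, and a $p$-power of $s$ is a regular invariant section. It can be chosen nonzero at any given point: on $T_0$ by induction, and elsewhere by the choice of $s'$. Taking $T=W$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, there is a sequence $X_i$ such that $i!\,K_{X_i}$ is not a very ample Cartier divisor. Apply the preceding sections to this sequence. By Proposition~\ref{prop:semiample}, for some fixed $m$ the system $|mN|$ defines a birational morphism onto a normal variety over $k^*$. The same then holds for almost all $i$.

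Since $N=\pi^*K_{X_i}$ and $K_{X_i}$ is ample, this morphism is $\pi$. Hence $mK_{X_i}$ is Cartier and very ample. For $i\ge m$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main} and \eqref{eq:deg}, the system $|mK_X|$ embeds $X$ with degree at most $m^nv_0$ in a projective space of bounded dimension. Integral subvarieties of bounded degree have finitely many Hilbert polynomials \cite{Kle}. The universal families over the corresponding Hilbert schemes over $\mathbb F_p$ give the required family. The Cartier index of $K_X$ divides $m$, and $m^nK_X^n$ is an integer at most $m^nv_0$.
\end{proof}

\end{document}
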